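\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[On lifting abelian varieties and group schemes]{On lifting polarized
abelian varieties and finite group schemes to a given ring.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction.}

Let $k$ be a field of characteristic $p>0$, not necessarily perfect. Fix a
complete noetherian local ring $R$ with maximal ideal $\m$ and residue field
$k$. We ask whether the following objects over $k$ lift to $R$:

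\smallskip

(Gr) a finite commutative group scheme $G$;

(Pol) an abelian variety $A$ with a polarization $\lambda$ of arbitrary degree;

(Iso) a \emph{$p$-isogeny} (cf. \cite{FC}), i.e. an isogeny
$f:(A,\lambda)\to(B,\mu)$ of principally polarized abelian varieties with
$f^\vee\mu f=p^r\lambda$ for some $r$.

\smallskip

\noindent A lifting of a group scheme is required to be finite, flat and
commutative. In the last two cases we put $G=\ker\lambda$ and $G=\ker f$,
respectively.

For group schemes the question was posed by Oort and Mumford \cite{OM}, who
proved that $G$ lifts to \emph{some} domain of characteristic zero. The
corresponding theorem for $(A,\lambda)$ is due to Mumford, Norman and Oort
\cite{Mu1}, \cite{NO}. In both cases ramification is in general unavoidable.
Liftings to a \emph{prescribed} ring were constructed by Norman \cite{N} for
polarized abelian varieties and by Roubaud \cite{Ro} for group schemes. Their
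theorems concern perfect fields and absolute ramification indices in the range
$2\le e\le p-1$, which is empty for $p=2$. We determine all rings $R$ over
which lifting is always possible.

\medskip

\noindent\textbf{Main Theorem.}
{\itshape
\textup{(1)} All polarized abelian varieties over $k$ lift to $R$ if and only if
$p=ab+cd$ for some $a,b,c,d\in\m$.

\textup{(2)} All finite commutative group schemes over $k$ lift to $R$ if and
only if $p=ab$ for some $a,b\in\m$. The same holds for $p$-isogenies.

\textup{(3)} Suppose that $R$ is a discrete valuation ring with uniformizer $p$.
A given object of any of the three kinds lifts to $R$ if and only if all the
groups $H_m=G[p^{m+1}]/G[p^m]$, $m\ge0$, are truncated Barsotti--Tate groups of
level one.}

\medskip

The condition in (3) means that $\ker F=\im V$ on the Dieudonn\'e module of
$H_m$ over the perfect closure of $k$.

We prove the theorem by lifting the whole chain of abelian varieties
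$A/G[p^i]$, where in case (Gr) we first embed $G$ in some $A$. The de Rham
homology of this chain is rigid, so it is enough to lift the Hodge filtration.
The latter splits into blocks of rank at most four, and each block is lifted by
a formula linear in $a,b,c,d$. The infinitesimal steps involve only square zero
ideals. This is why there is no restriction on $p$ or on the ramification.

\medskip

\noindent\textbf{Remark.} For complete discrete valuation rings of mixed
characteristic the theorem decides the question for each individual object. If
$e\ge2$ everything lifts, and if $e=1$ part (3) applies. For instance, every
polarized abelian variety over $k$ lifts to $\Lambda[\sqrt p\,]$, where
$\Lambda$ is a Cohen ring of $k$, and every polarized abelian variety over
$\F_2$ lifts to $\Z_2[\sqrt{-1}]$. The conditions in (1) and (2) are different,
since $p$ is a prime element of the regular ring
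$\Lambda[[a,b,c,d]]/(ab+cd-p)$.

\medskip

The passage from isogenies to filtrations in a rigid diagram of modules is the
method of local models of de Jong, Deligne--Pappas and Rapoport--Zink
\cite{dJ1}, \cite{DP}, \cite{RZ}. De Jong \cite{dJ2} also studied the moduli of
inseparable polarizations by stratifying according to the type of the kernel.
Our diagrams are not the periodic ones of \cite{RZ}, but are of the kind that
underlies the linked Grassmannians of \cite{Os}. For perfect $k$, liftings of
group schemes to $W(k)$ can be studied through Fontaine's Honda systems
\cite{F}. Koch \cite{K} did this for subgroups of Witt vector groups, and our
proof of necessity in (3) belongs to the same circle of ideas.

Recently Q.~Li \cite{L1}, \cite{L2} found the optimal ramification bounds for
lifting points of the parahoric local models of $GL_n$ and $GSp_{2g}$ to
discrete valuation rings with finite residue field. His results overlap with
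ours when the $p$-primary part of $G$ is killed by $p$, and there his bound is
also $e\ge 2$. Kernels of higher exponent are not covered by parahoric models.

\section{Deformations of abelian schemes.}

This section collects the standard facts that we need. For an abelian scheme
$A$ over a local ring $S$, let $D(A)$ be the dual of $H^1_{dR}(A/S)$ and let
$L(A)=\ker(D(A)\to\mathrm{Lie}\,A)$ be the Hodge filtration. By a
\emph{thickening} $S'\to S$ we mean one of the following:

\smallskip

-- a surjection of artinian local rings of residue characteristic $p$ whose
kernel has square zero, with the trivial divided powers (these are nilpotent,
also for $p=2$);

-- the map $W=W(k')\to k'$ for a perfect field $k'$ of characteristic $p$.

\smallskip

\noindent We write $D(A)_{S'}$ for the dual of $H^1_{cris}(A/S')$.

\begin{theorem}\label{cris}
Let $S'\to S$ be a thickening.

\textup{(i)} $A\mapsto D(A)_{S'}$ is an additive functor from abelian schemes
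over $S$ to free $S'$-modules, and it reduces to $D(A)$ over $S$. For a lifting
$A'$ of $A$ to $S'$ there is a functorial identification $D(A')=D(A)_{S'}$.

\textup{(ii)} The first Chern class of the Poincar\'e bundle gives a perfect
pairing $\langle\ ,\ \rangle$ between $D(A)_{S'}$ and $D(A^\vee)_{S'}$, for which
dual homomorphisms are adjoint. For every lifting $A'$ the annihilator of
$L(A')$ is $L(A'^\vee)$.

\textup{(iii)} If $h:A\to A^\vee$ is symmetric, then the form
$\langle x,hy\rangle$ on $D(A)_{S'}$ is alternating.

\textup{(iv)} In the artinian case, $A'\mapsto(A'\otimes S,L(A'))$ is an
equivalence from abelian schemes over $S'$ to pairs consisting of an abelian
scheme $A$ over $S$ and a direct summand of $D(A)_{S'}$ lifting $L(A)$.

\textup{(v)} For $S'=W$, the module $M(A)=D(A)_W$ is the covariant Dieudonn\'e
module of $A$, and $VM(A)$ is the preimage of $L(A)$. If $H\subset A$ is a
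finite subgroup of $p$-power order, then $M(A)\subset M(A/H)$ and the quotient
is the Dieudonn\'e module of $H$, which is an exact functor of $H$.
\end{theorem}

\begin{proof}
For (i) and (ii) see \cite[\S7]{BO} and \cite[2.5, 5.1]{BBM}. Part (iv) is the
Grothendieck--Messing theorem \cite[Ch.~V]{Me}, \cite{MM}. For (v) see
\cite{Od}, \cite{BBM}.

We recall the reason for (iii), since for $p=2$ it says more than skew
symmetry. After an \'etale extension of the base, $h=\phi_{\cN}$ for a line
bundle $\cN$ (cf. \cite[1.2]{DP}). The form is then given by the Chern class of
$(p_1+p_2)^*\cN\otimes p_1^*\cN^{-1}\otimes p_2^*\cN^{-1}$ on $A\times A$. Now
$c_1(\cN)$ lies in $H^2_{cris}=\bigwedge^2H^1_{cris}$, and
$(p_1+p_2)^*-p_1^*-p_2^*$ takes $\xi\wedge\eta$ to the alternating tensor
$\xi\otimes\eta-\eta\otimes\xi$.
\end{proof}

We also use two results on finite group schemes, due to Raynaud
\cite[3.1.1]{BBM} and to Tate and Oort \cite{TO}, respectively.

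\begin{theorem}\label{fin}
\textup{(i)} A finite locally free commutative group scheme over a local ring is
a closed subgroup of an abelian scheme.

\textup{(ii)} The group $\alpha_p$ lifts to $R$ if and only if $p=ab$ with
$a,b\in\m$.
\end{theorem}

\section{Proof of the Main Theorem.}

We treat the three cases together. First we attach to each object a chain of
abelian varieties and reduce its lifting to linear algebra. Then we solve the
linear problem with the help of a normal form (Lemma \ref{normal}).

In case (Gr) the prime-to-$p$ part of $G$ is an \'etale direct factor and lifts
to $R$. We discard it and embed $G$ in an abelian variety $A$. In the other two
cases $G$ will from now on denote the $p$-primary part of the kernel. This does
not change the groups $H_m$. Fix $r$ with $p^rG=0$. In case (Iso) we take the
$r$ for which $f^\vee\mu f=p^r\lambda$.

A \emph{chain} in an additive category is a diagram
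\[
D_0\rightleftarrows D_1\rightleftarrows\dots\rightleftarrows D_r,\qquad
u:D_i\to D_{i+1},\quad v:D_{i+1}\to D_i,\qquad uv=p,\quad vu=p.
\]
Put $A_i=A/G[p^i]$. The kernel $H_i$ of the projection $u:A_i\to A_{i+1}$ is
killed by $p$. Hence there are unique maps $v$ making $A_\bullet$ a chain of
abelian varieties.

To keep track of polarizations, define for $0\le i,j\le r$
\[
\begin{array}{lll}
i^*=i, & \kappa(i,j)=\min(i,j) & \text{in case (Pol)},\\[2pt]
i^*=r-i, & \kappa(i,j)=\min(i+j,r) & \text{in case (Iso)}.
\end{array}
\]
In both cases $\kappa$ is symmetric, and $\kappa(i,j+1)-\kappa(i,j)$ equals $1$
for $j<i^*$ and $0$ for $j\ge i^*$. A \emph{polarization} of a chain of abelian
schemes is a family of homomorphisms $\lambda_{ij}:A_j\to A_i^\vee$ such that
$\lambda_{00}$ is a polarization and
\begin{equation}\label{pol}
(u^i)^\vee\lambda_{ij}\,u^j=p^{\kappa(i,j)}\lambda_{00}.
\end{equation}
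Our chain has a polarization with $\lambda_{00}=\lambda$. In case (Pol) write
$\lambda=\tau u^r$, where $\tau:A_r\to A_0^\vee$ has degree prime to $p$, and put
\[
\lambda_{ij}=(v^i)^\vee\tau u^{r-j}\quad(i\le j),\qquad
\lambda_{ij}=\lambda_{ji}^\vee\quad(i>j).
\]
In case (Iso) we have $A_r=B$ and $u^r=f$, and we put
\[
\lambda_{ij}=(v^i)^\vee\lambda v^j\quad(i+j\le r),\qquad
\lambda_{ij}=(u^{r-i})^\vee\mu u^{r-j}\quad(i+j>r).
\]

\bigskip

Now we introduce the linear counterparts of these notions. A chain of modules
over a ring $S$ will always consist of free modules of the same finite rank.
For $0\le m\le r$, let $S(m)$ be the chain with all terms equal to $S$ whose
maps between the terms $j$ and $j+1$ are
\[
(u,v)=(p,1)\quad\text{for }j<m,\qquad (u,v)=(1,p)\quad\text{for }j\ge m.
\]
If $D$ is a chain of $S$-modules and $x\in D_m$, we call $m$ the \emph{level}
of $x$. We put $x_i=u^{i-m}x$ for $i\ge m$ and $x_i=v^{m-i}x$ for $i\le m$. The
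vectors $x_i\in D_i$ define a morphism $S(m)\to D$, and this gives
$\Hom(S(m),D)=D_m$. A \emph{frame} of $D$ is a family of elements $x$ of various
levels such that, for each $i$, the vectors $x_i$ form a basis of $D_i$.

A \emph{form} on $D$ is an alternating form $\psi$ on $\bigoplus D_i$ such that,
for each $x\in D_i$, the maps $\psi(x,\cdot):D_j\to S$ constitute a morphism
$D\to S(i^*)$. This implies
\begin{equation}\label{scale}
\psi(u^ix,u^jy)=p^{\kappa(i,j)}\psi(x,y)\qquad(x,y\in D_0).
\end{equation}
It also implies that, for $x$ and $y$ of any levels, $\psi(x_i,y_j)$ equals
$\psi(x,y)$ times a non-negative power of $p$ which depends only on $i$, $j$ and
the levels. A \emph{hyperbolic pair} consists of $x\in D_m$ and $x'\in D_{m^*}$
with $\psi(x,x')=1$.

\emph{In cases \textup{(Pol)} and \textup{(Iso)} all chains of abelian schemes
will be polarized, all chains of modules will carry a form, and frames will be
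required to consist of mutually orthogonal hyperbolic pairs. In case
\textup{(Gr)} everything said about forms is to be ignored.}

A chain with a frame is determined by the list of levels, and it comes by base
change from a chain with a frame over $\Z$. To see the latter for one hyperbolic
pair, take the lattices in $\Q w\oplus\Q w'$ spanned by $x_i=p^{-\min(i,m)}w$
and $x'_i=p^{-\min(i,m^*)}w'$. Let $u$ be the inclusion, let $v=p$, and define
$\psi$ by \eqref{scale} and $\psi(x,x')=1$. Its values are integers by the
observation following \eqref{scale}. In this model one computes
\begin{equation}\label{values}
\psi(x_i,x'_{i^*})=p^{|i-m|},\qquad
\psi(x_0,x'_0)=\begin{cases}p^m&\text{in case (Pol)},\\
1&\text{in case (Iso)}.\end{cases}
\end{equation}

Our first lemma is an analogue of the rigidity of periodic lattice chains
(cf. \cite{dJ1}, \cite{RZ}).

\begin{lemma}\label{rigid}
\textup{(i)} Let $D$ be a chain over a local ring $S$, and let $I\subset S$ be a
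proper ideal. Every frame of $D/ID$ lifts to a frame of $D$.

\textup{(ii)} Let $D$ be a chain over $k$. If $D$ has a frame over some
extension field of $k$, then it has a frame.
\end{lemma}

\begin{proof}
In case (Gr), part (i) is Nakayama's lemma. Part (ii) is the Noether--Deuring
theorem: finite-dimensional modules over a $k$-algebra which become isomorphic
over an extension field are isomorphic.

In the other cases, let $x,x'$ be any hyperbolic pair in $D$. The corresponding
morphism $S(m)\oplus S(m^*)\to D$ has the left inverse
$(\psi(\cdot,x'),\psi(x,\cdot))$. Therefore $D=D'\oplus D''$, where $D'$ has the
frame $x,x'$ and $D''$ consists of the vectors orthogonal to $x$ and $x'$. Such
vectors are orthogonal to all of $D'$.

To prove (i), lift one pair of the given frame and multiply $x'$ by a unit
congruent to $1$ modulo $I$ so that $\psi(x,x')=1$. The remaining pairs form a
frame of $D''/ID''$, and we conclude by induction on the rank.

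To prove (ii), let $\rho(D)$ be the sum over $i$ of the ranks of the pairings
$\psi:D_i\times D_{i^*}\to k$. It is additive in orthogonal sums and does not
change under field extension. Since $p=0$ in $k$, formula \eqref{values} gives
$\rho(D')=2$ for the chain spanned by a hyperbolic pair. So the hypothesis
implies $\rho(D)=\mathrm{rank}\,D$. Any non-zero chain satisfying this equality
contains a hyperbolic pair, and the complement $D''$ satisfies it again. By
induction $D$ has a frame.
\end{proof}

Let $A_\bullet$ be a polarized chain over $S$ and let $S'\to S$ be a thickening.
Since the maps $u$ are isogenies, \eqref{pol} implies
\[
\lambda_{ji}=\lambda_{ij}^\vee,\qquad
\lambda_{i,j+1}u=p^{\delta}\lambda_{ij},\qquad
\lambda_{ij}v=p^{1-\delta}\lambda_{i,j+1},
\]
where $\delta=\kappa(i,j+1)-\kappa(i,j)$. Apply Theorem \ref{cris}(iii) to the
symmetric homomorphism $(\lambda_{ij})$ of $\prod A_i$. We find that
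$\psi(x,y)=\langle x,\lambda_{ij}y\rangle$ is a form on the chain
$D(A_\bullet)_{S'}$. Over $S$ the Hodge filtration is isotropic for this form.

\begin{lemma}\label{transfer}
Let $A_\bullet$ be the chain attached to one of our objects over $k$. Let $P$ be
a chain of $R$-modules with a frame, and let $\cL_i\subset P_i$ be direct
summands, stable under $u$ and $v$, with $\psi(\cL_i,\cL_j)=0$ for all $i,j$. If
$(P,\cL)\otimes k$ is isomorphic to $(D(A_\bullet),L(A_\bullet))$, then the
object lifts to $R$.
\end{lemma}

\begin{proof}
Put $R_n=R/\m^n$. We construct successive liftings $A^{(n)}_\bullet$ of
$A_\bullet$ to $R_n$, together with isomorphisms
\[
\gamma_n:(P,\cL)\otimes R_n\to(D(A^{(n)}_\bullet),L(A^{(n)}_\bullet)).
\]
For $n=1$ these are given. By Lemma \ref{rigid}(i), the image under $\gamma_n$
of the frame of $P$ lifts to a frame of $D(A^{(n)}_\bullet)_{R_{n+1}}$. Hence
$\gamma_n$ lifts to an isomorphism
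$\gamma_{n+1}:P\otimes R_{n+1}\to D(A^{(n)}_\bullet)_{R_{n+1}}$ which respects
the forms.

By Theorem \ref{cris}(iv) the image of $\cL_i$ defines a lifting $A_i^{(n+1)}$.
The maps $u$ and $v$ lift because they preserve $\cL$. The maps $\lambda_{ij}$
lift by Theorem \ref{cris}(ii), because $\psi(\cL_i,\cL_j)=0$. All relations
between these maps persist, since liftings of homomorphisms are unique. A
homomorphism lifting a polarization is a polarization. This completes the
induction.

In case (Gr) the kernels of the isogenies $u^r$ form a compatible system of
finite flat group schemes over the rings $R_n$, and its limit lifts $G$. In case
(Pol) the system $(A_0^{(n)},\lambda_{00})$ is algebraizable by Grothendieck's
existence theorem, because the pull-back of the Poincar\'e bundle by
$(1,\lambda_{00})$ is ample. In case (Iso) the same theorem applies to
$(A_0^{(n)},\lambda_{00})$, to $(A_r^{(n)},\lambda_{rr})$ and to the map $u^r$
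between them.
\end{proof}

Let $k'$ be the perfect closure of $k$, and put $W=W(k')$ and
$M_i=M(A_i\otimes k')$. By means of $u$ we regard all $M_i$ as lattices in one
vector space. Theorem \ref{cris}(v) shows that
\begin{equation}\label{geod}
M_i=M_r\cap p^{-i}M_0
\end{equation}
and that $M_{m+1}/M_m$ is the Dieudonn\'e module of $H_m\otimes k'$. Since
$F^{-1}=p^{-1}V$, on this module we have
\begin{equation}\label{defect}
\ker F/\im V=(M_{m+1}\cap p^{-1}VM_m)\,/\,(VM_{m+1}+M_m).
\end{equation}
Denote the dimension of this $k'$-space by $s_m$. The condition in part (3) of
the Main Theorem says that all $s_m$ vanish.

\begin{lemma}\label{normal}
The chain $D(A_\bullet)$ over $k$ has a frame with the following properties.

\textup{(i)} Each $L_i=L(A_i)$ is spanned by the basis vectors $x_i$ that it
contains, and every element $x$ of the frame is of one of four types:

\smallskip

\emph{full:} $x_i\in L_i$ for all $i$;

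\emph{empty:} $x_i\notin L_i$ for all $i$;

\emph{rising at $m$:} $x$ has level $m$, and $x_i\in L_i$ exactly for $i>m$;

\emph{falling at $m$:} $x$ has level $m+1$, and $x_i\in L_i$ exactly for
$i\le m$.

\smallskip

\noindent Here $0\le m<r$.

\textup{(ii)} There are $s_m$ elements rising at $m$ and $s_m$ elements falling
at $m$.

\textup{(iii)} In a hyperbolic pair of the frame, one element is full if and
only if the other is empty. In case \textup{(Pol)} each remaining pair consists
of two elements of the same type. In case \textup{(Iso)} it consists of an
element rising at some $m$ and an element falling at $r-1-m$.
\end{lemma}

We postpone the proof to the end of the paper and first deduce the theorem.

\bigskip

\noindent\emph{Proof of the Main Theorem:}

\medskip

\emph{Sufficiency.} In parts (1), (2) and (3), respectively, put
\[
U=\Z[a,b,c,d]/(ab+cd-p),\qquad U=\Z[a,b]/(ab-p),\qquad U=\Z.
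\]
The ring $U$ has no $p$-torsion. By hypothesis there is a homomorphism $U\to R$
taking the variables into $\m$. Choose a frame of $D(A_\bullet)$ as in Lemma
\ref{normal}, and let $P$ be the chain over $U$ with the same frame. By Lemma
\ref{transfer} it suffices to find isotropic direct summands
$\cL_i\subset P_i$, stable under $u$ and $v$, which reduce to $L_i$.

We define $\cL_i$ as a direct sum. A full element $x$ contributes $Ux_i$ and an
empty one contributes nothing. In part (3) there are no other elements. In
general, fix $m$. After numbering the elements rising at $m$ and those falling
at $m$, we identify their span in each $P_i$ with $U^{s_m}\oplus U^{s_m}$, the
rising elements coming first. Between the terms $m$ and $m+1$ we have
\[
u(\xi,\eta)=(\xi,p\eta),\qquad v(\xi,\eta)=(p\xi,\eta),
\]
and at all other places $u$ and $v$ are scalars. Suppose that $\alpha$ and
$\beta$ are $s_m\times s_m$ matrices over $U$ which vanish over $k$ and satisfy
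$\alpha\beta=\beta\alpha=p$. We let these elements contribute
\begin{equation}\label{graph}
\{(\alpha\eta,\eta)\}\quad\text{for }i\le m,\qquad
\{(\xi,\beta\xi)\}\quad\text{for }i>m.
\end{equation}
These summands have the right reduction. They are stable, because
$u(\alpha\eta,\eta)=(\alpha\eta,\beta\alpha\eta)$ and
$v(\xi,\beta\xi)=(\alpha\beta\xi,\beta\xi)$.

It remains to choose $\alpha$ and $\beta$ so that $\cL$ is isotropic. We have
$p^i\cL_i=u^iv^i\cL_i\subset u^i\cL_0$ and $U$ has no $p$-torsion. Hence by
\eqref{scale} it is enough to check that $\psi(\cL_0,\cL_0)=0$. The vectors
coming from full elements are orthogonal to $\cL_0$, as their partners are
empty.

In case (Gr) take the scalar matrices $\alpha=a$ and $\beta=b$. There is nothing
more to check.

In case (Iso) take the same matrices, with the following numbering. Let
$x^{m,l}$, $1\le l\le s_m$, be the elements rising at $m$, and let $y^{r-1-m,l}$
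be the partner of $x^{m,l}$. Replacing a pair $(x,x')$ by $(x',-x)$ if
necessary, we may assume that the rising element comes first in each pair. The
contribution to $\cL_0$ is spanned by the vectors
$z^{m,l}=y_0^{m,l}+ax_0^{m,l}$. Clearly $\psi(z^{m,l},z^{n,l'})=0$ unless
$n=r-1-m$ and $l'=l$. In that case it equals $a-a=0$ by \eqref{values}.

In case (Pol) the elements rising at $m$ form $s_m/2$ hyperbolic pairs, and so
do those falling at $m$. Match each rising pair $x,x'$ with a falling pair
$y,y'$, and take $\alpha$ and $\beta$ block diagonal with the respective blocks
\[
\begin{pmatrix}a&c\\ d&-b\end{pmatrix},\qquad
\begin{pmatrix}b&c\\ d&-a\end{pmatrix}.
\]
Their product in either order is $ab+cd=p$. Different blocks are orthogonal, and
inside one block \eqref{values} gives
\[
\psi(y_0+ax_0+dx'_0,\;y'_0+cx_0-bx'_0)=p^{m+1}-p^m(ab+cd)=0.
\]
This proves all the existence statements.

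\medskip

\emph{Necessity in \textup{(2)}.} Choose an elliptic curve $E$ over $\F_p$ whose
Frobenius $\pi$ satisfies $\pi^2=-p$. Such a curve exists for every $p$ by
Deuring's theorem. Then $\pi$ is a $p$-isogeny with kernel $\alpha_p$, and
Theorem \ref{fin}(ii) gives both assertions.

\medskip

\emph{Necessity in \textup{(1)}.} Let $A=(E\times E)\otimes k$, identified with
its dual in the usual way, and let
\[
\lambda=\begin{pmatrix}p&\pi\\-\pi&p\end{pmatrix}
=\pi\begin{pmatrix}-\pi&1\\-1&-\pi\end{pmatrix}.
\]
The first matrix is hermitian and positive definite, with determinant
$\chi=p(p-1)$. So $\lambda$ is a polarization of degree $\chi^2$. The last
matrix has determinant $1-p$, hence $G=\alpha_p\times\alpha_p$. We take $r=1$.
Then $s_0=2$, and the frame of Lemma \ref{normal} consists of one rising pair
and one falling pair.

Suppose that $(\cA,\tilde\lambda)$ is a lifting to $R$. We claim that
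$\ker\tilde\lambda$ is killed by $\chi$. \'Etale locally
$\tilde\lambda=\phi_{\cN}$. The theta group of $\cN$ is a central extension of
$\ker\tilde\lambda$ by $\mathbb{G}_m$ with perfect commutator pairing (cf.
\cite[\S23]{Mu2}; perfectness is checked on fibers). It acts on the locally free
module $H^0(\cN)$ of rank $\chi$, with $\mathbb{G}_m$ acting by homotheties. A
commutator has determinant $1$, so the $\chi$-th power of the pairing is
trivial. This proves the claim.

Thus the $p$-primary part $\cG$ of $\ker\tilde\lambda$ is killed by $p$. The
formulas used over $k$ now make $\cA\rightleftarrows\cA/\cG$ a polarized chain
$\cA_\bullet$ lifting $A_\bullet$. The chain $D(\cA_\bullet)$ carries a form, as
one sees modulo each $\m^n$, and our frame lifts to it by Lemma \ref{rigid}(i).
In the lifted frame the two Hodge filtrations have the shape \eqref{graph}, for
some $2\times2$ matrices $\alpha,\beta$ with entries in $\m$. Stability under
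$u$ gives $\beta\alpha=p$. The pairing between $D(\cA_0)$ and $D(\cA_1)$ is
\[
\psi\big((\xi,\eta),(\xi',\eta')\big)=\xi^tJ\xi'+\eta^tJ\eta',\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
so isotropy gives $\alpha^tJ+J\beta=0$. Multiplying by $\alpha$ on the right we
get $p=-\det\alpha$, which is an expression of the required kind.

\medskip

\emph{Necessity in \textup{(3)}.} A lifting of the object yields a lifting $\cG$
of $G$. Since $R$ is a Cohen ring, the inclusion $k\subset k'$ lifts to a
homomorphism $R\to W$, and we may assume $R=W$. Embed $\cG$ in an abelian scheme
$\cA$. The numbers $s_m$ depend only on $G$, so we may compute them from the
special fiber of $\cA$.

By Theorem \ref{cris}(i) we have $M_0=D(\cA)$ and $M_r=D(\cA/\cG)$. For $i=0,r$
write $M_i=\cL_i\oplus T_i$, where $\cL_i$ is the Hodge filtration and $T_i$ is
a complement. Then $VM_i=\cL_i\oplus pT_i$. If we identify $pT_i$ with $T_i$,
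the inclusions $M_0\subset M_r$ and $VM_0\subset VM_r$ have matrices
\[
\begin{pmatrix}h_1&h\\0&h_2\end{pmatrix},\qquad
\begin{pmatrix}h_1&ph\\0&h_2\end{pmatrix}.
\]
Let $C_1,C_2$ be the cokernels of the injective maps $h_1,h_2$; they have finite
length. Then $M_r/M_0$ and $VM_r/VM_0$ are extensions of $C_2$ by $C_1$. Up to a
common sign, their classes are those of $h$ and $ph$ in
\[
\Ext^1_W(C_2,C_1)=\Hom(T_0,\cL_r)\big/\big(h_1\Hom(T_0,\cL_0)
+\Hom(T_r,\cL_r)h_2\big).
\]

Fix $n$, and let $\partial:C_2[p^n]\to C_1/p^nC_1$ be the connecting map of the
first extension. That of the second is $p\partial$. Since $V$ induces a
semilinear bijection between the two middle terms, their $p^n$-torsion
submodules have the same length. Hence the images of $\partial$ and $p\partial$
have the same length, which forces $\partial=0$. As $n$ is arbitrary, the
generators in a cyclic decomposition of $C_2$ lift to elements of $M_r/M_0$ with
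the same annihilators. Thus the first extension splits, and we can change $T_0$
and $T_r$ so that $h=0$.

Now $T_0\subset T_r$. Put $\cL_i=\cL_r\cap p^{-i}\cL_0$ and
$T_i=T_r\cap p^{-i}T_0$. By \eqref{geod} we have $M_i=\cL_i\oplus T_i$ and
$VM_i=\cL_i\oplus pT_i$ for all $i$. The numerator and the denominator in
\eqref{defect} are then both equal to $\cL_{m+1}\oplus T_m$. Therefore $s_m=0$
for all $m$, as required. \qed

\bigskip

\noindent\emph{Proof of Lemma \ref{normal}:}

\medskip

\emph{Step 1.} We begin with a statement about lattices. Let $\Lambda$ be a
complete discrete valuation ring with uniformizer $p$ and fraction field $K$.
Let $P$ be a chain over $\Lambda$, let $L_i\subset P_i/pP_i$ be subspaces, and
let $Q_i\subset P_i$ be their preimages. By means of $u$ we regard all $P_i$ and
$Q_i$ as lattices in $N=P_0\otimes K$. Call $(P,L)$ \emph{admissible} if

\smallskip

(a) $P_i=P_r\cap p^{-i}P_0$ and $Q_i=Q_r\cap p^{-i}Q_0$ for all $i$;

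(b) $P_r/P_0$ and $Q_r/Q_0$ have the same elementary divisors;

(c) $\psi:P_i\times P_j\to\Lambda$ is perfect and $L_j=L_i^\perp$, for
$(i,j)=(0,r)$ in case (Pol), and for $(i,j)=(0,0)$ and $(r,r)$ in case (Iso).

\smallskip

\noindent Assume that $(P,L)$ is admissible. We claim that $N$ has a basis which
splits the four lattices $P_0,Q_0,P_r,Q_r$, in the sense that each of them is
the sum of its intersections with the coordinate lines. Moreover, let $\psi_0$
be the form on $N$ extending $\psi|_{P_0}$. We claim that the basis can be
chosen to consist of pairs $w,w'$ spanning mutually orthogonal non-degenerate
planes.

Since $pP_i\subset Q_i\subset P_i$, each of $\{P_0,Q_0\}$ and $\{P_r,Q_r\}$
defines a simplex of the building of $GL(N)$. Any two simplices lie in one
apartment \cite[7.4.18]{BT}, and this is the first assertion.

For the second, note that $\psi$ on $P_i\times P_j$ is $p^{\kappa(i,j)}\psi_0$.
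So $\psi_0$ is non-degenerate, and for $(i,j)$ as in (c) we have
\[
P_j=p^{-\kappa(i,j)}P_i^\vee,\qquad Q_j=p^{1-\kappa(i,j)}Q_i^\vee,
\]
where duals are taken with respect to $\psi_0$. Thus duality permutes the four
lattices up to powers of $p$. Take any basis which splits them, and let $\varpi$
be the projector onto one of its coordinate lines. It can be written as
$\varpi(z)=\psi_0(z,w')w$ with $\psi_0(w,w')=1$. Since $\varpi$ preserves the
four lattices, so does its adjoint $\varpi^\dagger(z)=\psi_0(w,z)w'$. As
$\psi_0$ is alternating, $\varpi\varpi^\dagger=\varpi^\dagger\varpi=0$. Hence all
four lattices are compatible with the decomposition
\[
N=Kw\oplus Kw'\oplus\{w,w'\}^\perp.
\]
Their intersections with the last summand satisfy the same inclusion and duality
relations. The claim follows by induction on $\dim N$.

\bigskip

\emph{Step 2.} Rescale each basis vector $w$ so that $P_0\cap Kw=\Lambda w$, and
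write
\[
P_r\cap Kw=p^{-n}\Lambda w,\qquad Q_0\cap Kw=p^{\epsilon}\Lambda w,\qquad
Q_r\cap Kw=p^{\epsilon'-n}\Lambda w,
\]
with $\epsilon,\epsilon'\in\{0,1\}$. Put $\bar n=n+\epsilon-\epsilon'$. By (a),
both $n$ and $\bar n$ lie between $0$ and $r$, the basis splits all $P_i$ and
$Q_i$, and
\[
P_i\cap Kw=p^{-\min(i,n)}\Lambda w,\qquad
Q_i\cap Kw=p^{\epsilon-\min(i,\bar n)}\Lambda w.
\]
So, if we disregard the form, the elements $x=p^{-n}w\in P_n$ are a frame of
$P$. Comparing the two formulas, we see that the reduction of $x$ is full,
empty, rising at $n$, or falling at $n-1$ according as $(\epsilon,\epsilon')$ is
$(0,0)$, $(1,1)$, $(1,0)$ or $(0,1)$. This gives property (i).

The number of elements rising at $m$ minus the number falling at $m$ equals
$\#\{w:\bar n>m\}-\#\{w:n>m\}$. This difference is zero by (b). Moreover, the
line $Kw$ contributes to the quotient
\begin{equation}\label{count}
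(P_{m+1}\cap p^{-1}Q_m)\,/\,(Q_{m+1}+P_m)
\end{equation}
exactly when $n>m$, $x_m\in Q_m$ and $x_{m+1}\notin Q_{m+1}$, that is, when $x$
is falling at $m$. The contribution then has length one. So the numbers of
elements rising and falling at $m$ both equal the length of \eqref{count}.

Now consider a pair $w,w'$ and the corresponding elements $x,x'$. In case (Pol)
we have $P_r=P_0^\vee$, so the levels of $x$ and $x'$ both equal the valuation
of $\psi_0(w,w')$. In case (Iso) perfectness on $P_0$ shows that $\psi_0(w,w')$
is a unit, and perfectness on $P_r$ then shows that the two levels add up to
$r$. In both cases the levels are $n$ and $n^*$, and
\[
\psi(x,x')=p^{\kappa(n,n^*)-n-n^*}\psi_0(w,w')
\]
is a unit. After rescaling $w'$ by a unit, the pair $x,x'$ is hyperbolic.

Finally, we use the condition $L_j=L_i^\perp$ of (c). In case (Pol) it says that
$x_0\in Q_0$ if and only if $x'_r\notin Q_r$, and similarly with $x$ and $x'$
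interchanged. In case (Iso) it says that, for $i=0$ and $i=r$, we have
$x_i\in Q_i$ if and only if $x'_i\notin Q_i$. Together with the relation between
the levels, this gives property (iii).

\bigskip

\emph{Step 3.} Take $\Lambda=W$ and $P=M_\bullet$, with the Hodge filtration, so
that $Q_i=VM_i$. This pair is admissible. Indeed, (a) and (b) follow from
\eqref{geod} and from the fact that $V$ is a semilinear automorphism of $N$. The
pairings in (c) are perfect because the corresponding $\lambda_{ij}$ have degree
prime to $p$: they are $\tau$ in case (Pol), and $\lambda$ and $\mu$ in case
(Iso). The Hodge filtrations are orthogonal to each other and of half
dimension, so $L_j=L_i^\perp$.

By Step 2 the chain $D(A_\bullet)\otimes k'=M_\bullet/pM_\bullet$ has a frame.
By Lemma \ref{rigid}(ii) the chain $D(A_\bullet)$ itself has a frame, although
this frame need not be adapted to the Hodge filtration.

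\bigskip

\emph{Step 4.} Let $\Lambda$ be a Cohen ring of $k$, and choose a homomorphism
$\Lambda\to W$ lifting $k\subset k'$. Let $P$ be the chain over $\Lambda$ with
the same frame as the one just found, so that $P/pP=D(A_\bullet)$. Put
$L_i=L(A_i)$. By Lemma \ref{rigid}(i) this frame lifts from
$M_\bullet/pM_\bullet$ to $M_\bullet$. We obtain an isomorphism
$P\otimes_\Lambda W\simeq M_\bullet$ which respects the forms and takes
$Q_i\otimes W$ to $VM_i$.

The map $\Lambda\to W$ is faithfully flat and preserves the uniformizer $p$.
Hence $(P,L)$ is admissible by Step 3. Apply Steps 1 and 2 to $(P,L)$ and reduce
the resulting frame modulo $p$. We get a frame of $D(A_\bullet)$ with properties
(i) and (iii). It also has property (ii), because \eqref{count} becomes
\eqref{defect} after tensoring with $W$ and so has length $s_m$. \qed

\end{document}
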